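# The Set of Trigonometric Circle Maps of Any Order with a Given Rotation Interval is Contractible

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the $2n$-parameter family of lifts
$$x\mapsto x+a+\sum_{j<n}(a_j\cos 2\pi jx+b_j\sin 2\pi jx)+b\sin 2\pi nx,\qquad b\ge 0 .$$
We prove that for every $n$ and every compact interval $I$, the maps with rotation interval $I$ form a contractible set. Nothing is assumed about the critical points. Unless $I$ is a single rational number, the set is a closed ball, and we give its dimension. Contractibility for $n=1$ is a theorem of Epstein, Keen and Tresser.

## 1. Introduction

A periodically forced oscillator is often modelled by a degree one map of the circle. Under weak forcing the map is invertible and has a rotation number. Under strong forcing it folds, and the rotation number spreads into an interval. One would like to know how this interval divides up parameter space.

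For Arnold's standard family, in which the forcing is a single harmonic, the basic picture is due to Boyland [Bo]. Epstein, Keen and Tresser [EKT] proved that the parameters with a given rotation interval form a contractible set. They conjectured that this set is a point when the endpoints are distinct and irrational. Rempe-Gillen and van Strien [RvS, §1] observed that this conjecture follows from their rigidity theorem, leaving the details to a sequel. Levin, Shen and van Strien [LSvS, §5] proved transversality at the critically finite standard maps.

Here we allow any finite number of harmonics. The resulting families were studied in [MSV] and [RvS] in the region where all critical points are real. However, a set of maps with a given rotation interval does not stay in that region. It may also contain many topological conjugacy classes, so results about a single class, such as those of [RvS] or [CvS], do not determine its topology. We know of no earlier proof that these sets are even connected when there is more than one harmonic.

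Our proof uses neither rigidity nor any control of the critical orbits. We first allow the maps to be composed with circle diffeomorphisms. In this larger space a rearrangement argument produces paths along which the rotation interval grows monotonically. We then remove the diffeomorphisms by lowering their dilatation in finitely many steps.

The results are stated in §2. In §3 we reduce them to two statements, Theorems D and E, which are proved by complex analytic methods in §4.

## 2. Definitions and statement of the results

Let $\mathbb T=\mathbb R/\mathbb Z$. A *lift* is a continuous map $G:\mathbb R\to\mathbb R$ with $G(x+1)=G(x)+1$. Lifts carry the uniform distance. The *rotation interval* $I(G)$ is the smallest closed interval containing the limit points of all the sequences $G^N(x)/N$.

Let $V_n$ be the $2n$-dimensional space of real trigonometric polynomials of period $1$, mean zero and degree at most $n$. It contains the $(2n-1)$-dimensional half-space
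$$H_n=\{\,Q+b\sin 2\pi nx:\ Q\in V_{n-1},\ b\ge0\,\},$$
whose boundary is $V_{n-1}$. Put
$$\mathcal T_n=\{x+a+P:\ a\in\mathbb R,\ P\in V_n\},\qquad \mathcal S_n=\{x+a+P:\ a\in\mathbb R,\ P\in H_n\}.$$
We call the degree of $P$ the *order* of the lift $x+a+P$. Every member of $\mathcal T_n$ is conjugate by a translation to a member of $\mathcal S_n$, and $\mathcal S_1$ is the standard family.

For a compact interval $I=[\alpha,\beta]$, set
$$\widehat R_I=\{F\in\mathcal T_n: I(F)=I\},\qquad R_I=\widehat R_I\cap\mathcal S_n .$$
When $\alpha<\beta$, let $\kappa\in\{0,1,2\}$ be the number of rational endpoints of $I$. We write $D^j$ for the closed $j$-dimensional ball.

**Theorem A.** *For every $n\ge1$ and every compact interval $I$, the set $R_I$ is non-empty, compact and contractible. More precisely:*

- *If $\alpha<\beta$, then $R_I$ is homeomorphic to $D^{2n-2+\kappa}$.*
- *If $I$ is a single irrational number, then $R_I$ is homeomorphic to $D^{2n-1}$.*
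- *If $I$ is a single rational number, then $R_I$ is a contractible polyhedron.*

**Theorem B.** *If $\alpha<\beta$, then $\widehat R_I$ is homeomorphic to $S^{2n-1}\times D^\kappa$.*

For $n=1$ we recover Conjecture B of [EKT], together with a transversality statement.

**Corollary C.** *Consider the standard family and let $\alpha<\beta$. Take a boundary curve of the set where $\min I(F)=\alpha$ and a boundary curve of the set where $\max I(F)=\beta$, each written as the graph of a function of $b$. These curves meet exactly once. Near that point, the difference of the two functions has difference quotients bounded away from zero. In particular, $R_I$ is a point when $\alpha$ and $\beta$ are irrational.*

## 3. Proof of Theorem A, Part I: Real analytic part

### 3.1 Monotone bounds

The monotone bounds of a lift $G$ are
$$G^+(x)=\max_{y\le x}G(y),\qquad G^-(x)=\min_{y\ge x}G(y).$$
Write $\rho^\pm(G)$ for the rotation number $\rho(G^\pm)$. The following facts are classical; see [CGT], [Mi] and [ALM, Chapter 3].

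**Theorem 3.1.1.**

1. *On non-decreasing lifts $A$, the function $\rho$ is continuous and non-decreasing, and $|A^N(x)-x-N\rho(A)|\le1$.*
2. *The function $t\mapsto\rho(A+t)$ takes each irrational value exactly once. If $A$ is not injective, it takes each rational value on an interval of positive length.*
3. *For every lift, $I(G)=[\rho^-(G),\rho^+(G)]$.*

In particular,
$$\rho^-(G)-1\le G(x)-x\le\rho^+(G)+1. \tag{1}$$
Hence a set of maps in $\mathcal T_n$ with uniformly bounded rotation intervals is bounded, and $R_I$ and $\widehat R_I$ are compact.

For an integer $N\ge1$, to be fixed in each application, define
$$\Lambda^\pm(G)=\{x:\ |G^N(x)-x-N\rho^\pm(G)|\le2\}.$$
These closed periodic sets depend upper semicontinuously on $G$. They are disjoint if $N(\rho^+(G)-\rho^-(G))>4$.

**Lemma 3.1.2.** *The sets $\Lambda^\pm(G)$ are non-empty. Given $N$ and a compact set $\mathcal K$ of lifts, there is $\eta>0$ with the following property. Let $G\in\mathcal K$ and $\|\tilde G-G\|<\eta$, and fix a sign $\pm$. If*
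$$\tilde G\ge G\quad\text{on }\ \Lambda^\pm(G)\cap G^{-1}(\Lambda^\pm(G)),$$
*then $\rho^\pm(\tilde G)\ge\rho^\pm(G)$. The same holds with both inequalities reversed.*

*Proof.* By symmetry we treat only the sign $+$. The leftmost $G$-preimage of any point lies in the closed set $\{G=G^+\}$. This set therefore contains arbitrarily long orbit segments. By compactness modulo $1$, it contains a forward orbit $(x_j)$, which is then an orbit of both $G$ and $G^+$.

This orbit lies in $\Lambda^+(G)$ by Theorem 3.1.1. If $\tilde G\ge G$ along it, then $x_{j+1}\le\tilde G^+(x_j)$, so $\rho^+(G)\le\rho^+(\tilde G)$.

For the reversed statement, take such an orbit for $\tilde G$. It satisfies $|\tilde G^N(x_j)-x_j-N\rho^+(\tilde G)|\le1$. If $\eta$ is small, uniform continuity puts both $x_j$ and $G(x_j)$ in $\Lambda^+(G)$. Now exchange the roles of $G$ and $\tilde G$. ∎

### 3.2 Two statements to be proved in §4

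**Theorem D (Density).** *Let $F\in\mathcal T_n$ have order $\ell\ge1$. The functions*
$$v+F'u-u\circ F,$$
*where $v$ is a real trigonometric polynomial of degree at most $\ell$, with constant term allowed, and $u\in C^\infty(\mathbb T,\mathbb R)$, are dense in $C(\mathbb T,\mathbb R)$.*

For a lift $G$, put
$$d_I(G)=\max\{|\rho^-(G)-\alpha|,\ |\rho^+(G)-\beta|\}.$$
From now on $r$ is a positive number, with $7r<\beta-\alpha$ if $\alpha<\beta$. The letter $D$ denotes a closed ball of any dimension, possibly a point. A *deformation* of a continuous family $(F_s)_{s\in D}$ in $\mathcal T_n$ is a homotopy relative to $\partial D$ along which the order of each $F_s$ stays constant.

**Theorem E (Straightening).** *Let $(F_s)_{s\in D}$ be a continuous family in $\mathcal T_n$. Let $(g_s)_{s\in D}$ be a $C^1$-continuous family of lifts of circle diffeomorphisms. Suppose that*

- *$g_s=\mathrm{id}$ and $d_I(F_s)\le r$ for $s\in\partial D$;*
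- *$d_I(g_s\circ F_s)\le3r$ for all $s\in D$.*

*Then $(F_s)$ can be deformed to a family on which $d_I\le4r$.*

### 3.3 Edges and their intersections

For a lift $G$ and a real number $\omega$, write
$$\{t:\rho^\pm(G+t)=\omega\}=[\,\underline a^\pm_\omega(G),\ \overline a^\pm_\omega(G)\,].$$
We call these endpoints *edges*. For irrational $\omega$ the two coincide, and we write $a^\pm_\omega$. Edges are $1$-Lipschitz in $G$, and they are non-increasing functions of $G^\pm$.

For $P\in V_n$, we evaluate an edge at $P$ by taking $G=\mathrm{id}+P$. An *edge difference* for $I$ is a function $\Delta=e^--e^+$, where
$$e^-\in\{\underline a^-_\alpha,\overline a^-_\alpha\},\qquad e^+\in\{\underline a^+_\beta,\overline a^+_\beta\}.$$
By (1),
$$\Delta(G)\ge\max(G-\mathrm{id})-\min(G-\mathrm{id})+\alpha-\beta-2. \tag{2}$$

In the rest of this subsection we assume $\alpha<\beta$.

**Lemma 3.3.1.** *Let $F_0\in\widehat R_I$. There are $Q\in V_n$ and a neighborhood $U$ of $F_0$ in $\mathcal T_n$ with the following property. Let $e^-$ and $e^+$ be any edges of the indicated signs, belonging to any rotation numbers. If both maps $x+e^\pm(P)+P$ lie in $U$, then for small $t>0$,*
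$$(e^--e^+)(P+tQ)\ge(e^--e^+)(P)+2t .$$
*If $F_0$ has order less than $n$, we may take $Q\in V_{n-1}$. If $F_0\in\mathcal S_n$, we may take $Q$ in the span of $H_n$.*

*Proof.* The map $F_0$ is not a translation. Choose $N$ so that $\Lambda^+(F_0)$ and $\Lambda^-(F_0)$ are disjoint. By Theorem D there are $v$ and $u$, with the degree of $v$ at most the order of $F_0$, such that
$$v+F'u-u\circ F>2\ \text{ on }\Lambda^+(F),\qquad v+F'u-u\circ F<-2\ \text{ on }\Lambda^-(F)$$
for $F=F_0$. These inequalities persist for $F$ near $F_0$.

With $h_t=\mathrm{id}+tu$ we have, uniformly for such $F$,
$$h_t^{-1}\circ(F+tv\mp t)\circ h_t=F+t\,(v\mp1+F'u-u\circ F)+O(t^2).$$
Conjugation preserves $\rho^\pm$, so Lemma 3.1.2 gives
$$\rho^+(F+tv-t)\ge\rho^+(F),\qquad \rho^-(F+tv+t)\le\rho^-(F).$$
Write $v=v_0+Q$ with $v_0$ constant and $Q\in V_n$. The last two inequalities imply
$$e^+(P+tQ)\le e^+(P)+t(v_0-1),\qquad e^-(P+tQ)\ge e^-(P)+t(v_0+1).$$
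Subtracting gives the estimate.

Finally, adding a constant to $u$ adds a multiple of $F_0'-1$ to $F_0'u-u\circ F_0$. If $F_0\in\mathcal S_n$ has order $n$, this lets us remove the term in $\cos2\pi nx$ from $v$. ∎

Let $\Delta$ be an edge difference for $I$, and let $\Sigma\subset V_n$ be its zero set. It is compact by (2). By the lemma, $\Sigma$ is locally a Lipschitz graph over a hyperplane transverse to $Q$, and $\Delta$ changes sign across it. Thus $\Sigma$ is a locally flat hypersurface. Likewise, $\Sigma\cap H_n$ is a manifold with boundary $\Sigma\cap V_{n-1}$.

Now put
$$\Delta_1=\overline a^-_\alpha-\underline a^+_\beta,\qquad \Delta_2=\underline a^-_\alpha-\overline a^+_\beta\le\Delta_1,$$
and call their zero sets $\Sigma_1$ and $\Sigma_2$. The set $\widehat R_I$ projects onto
$$\Omega=\{P\in V_n:\ \Delta_2(P)\le0\le\Delta_1(P)\}.$$
The fiber over $P$ is the interval
$$[\underline a^-_\alpha(P),\overline a^-_\alpha(P)]\cap[\underline a^+_\beta(P),\overline a^+_\beta(P)].$$
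For $P\in\Omega$ the map $\mathrm{id}+P$ is not monotone, so its monotone bounds are not injective. Theorem 3.1.1(2) then gives the following description.

- If $\kappa=0$, then $\Omega=\Sigma_1=\Sigma_2$.
- If $\kappa\ge1$, then $\Omega$ is a compact manifold bounded by the disjoint hypersurfaces $\Sigma_1$ and $\Sigma_2$.
- If $\kappa\le1$, every fiber is a point. If $\kappa=2$, the fiber is a point exactly over $\Sigma_1\cup\Sigma_2$.

In every case $\Omega$ and $\Omega\cap H_n$ are compact topological manifolds, possibly with boundary. The sets $\widehat R_I$ and $R_I$ are retracts of their products with $\mathbb R$, so they are absolute neighborhood retracts (ANRs).

### 3.4 Monotone rays

Increasing the amplitude of $P$ need not move the monotone bounds apart pointwise. It does so after the following change of coordinate in the range. For $F\in\mathcal T_n$, define
$$u_F(z)=|\{y>0:F(y)<z\}|-|\{y<0:F(y)\ge z\}|,$$
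where $|\cdot|$ is Lebesgue measure. Since $F$ is onto and has finite level sets, $u_F$ is an increasing homeomorphism, and it depends continuously on $F$. It is also a lift.

**Lemma 3.4.1.** *Let $F_\lambda=x+a+\lambda P$ for $\lambda\ge0$. Then $(u_{F_\lambda}\circ F_\lambda)^+$ is non-decreasing in $\lambda$, and $(u_{F_\lambda}\circ F_\lambda)^-$ is non-increasing in $\lambda$.*

*Proof.* For any $x$,
$$u_F(z)=x+|\{y>x:F(y)<z\}|-|\{y<x:F(y)\ge z\}|.$$
When $z=F^+(x)$ the last set is finite. Hence
$$(u_F\circ F)^+(x)=u_F(F^+(x))=x+|\{y>x:\ F(y)<F(x')\text{ for some }x'\le x\}|.$$
For $x'<y$, the inequality $F_\lambda(y)<F_\lambda(x')$ reads $y-x'<\lambda(P(x')-P(y))$. It persists when $\lambda$ increases. The lower bound is treated in the same way. ∎

**Lemma 3.4.2.** *Let $F_s=x+a_s+P_s$, $s\in D$, be a continuous family in $\mathcal T_n$. Suppose that $P_s\ne0$ for all $s$, and that $d_I(F_s)\le r$ on $\partial D$. Then $(F_s)$ can be deformed to a family on which $d_I\le4r$.*

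*Proof.* Put
$$F_{s,\lambda}=x+a_s+\lambda P_s,\qquad k_{s,\lambda}=u_{F_s}^{-1}\circ u_{F_{s,\lambda}},\qquad G_{s,\lambda}=k_{s,\lambda}\circ F_{s,\lambda}.$$
Then $k_{s,1}=\mathrm{id}$. Choose irrational numbers
$$\alpha_1\in(\alpha-2r,\alpha-r),\qquad \alpha_2\in(\alpha+r,\alpha+2r),$$
and choose $\beta_1,\beta_2$ similarly around $\beta$. We seek continuous functions $\lambda(s)>0$ and $\tau(s)$, equal to $1$ and $0$ on $\partial D$, such that
$$a^-_{\alpha_1}<\tau<a^-_{\alpha_2},\qquad a^+_{\beta_1}<\tau<a^+_{\beta_2}. \tag{3}$$
Here the edges are evaluated at $G_{s,\lambda}$. For $s\in\partial D$, the pair $(\lambda,\tau)=(1,0)$ does satisfy (3).

A number $\tau$ satisfying (3) exists exactly when $f_1<0<f_2$, where
$$f_1=a^-_{\alpha_1}-a^+_{\beta_2},\qquad f_2=a^-_{\alpha_2}-a^+_{\beta_1}.$$
These functions are continuous in $(s,\lambda)$, and $f_1<f_2$. By Lemma 3.4.1 they are non-decreasing in $\lambda$.

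We have $f_1<0$ at $\lambda=0$, because $G_{s,0}$ is monotone and $\alpha_1<\beta_2$. Since $P_s\neq0$ and $k_{s,\lambda}$ is an increasing lift, the oscillation of $G_{s,\lambda}-\mathrm{id}$ tends to infinity with $\lambda$. So $f_1\to\infty$ by (2). Just before the first zero of $f_1$ we therefore have $f_1<0<f_2$.

Thus, for each $s$, the admissible $\lambda>0$ form a non-empty interval, and admissibility is an open condition on $(s,\lambda)$. A partition of unity gives $\lambda(s)$, and a second one gives $\tau(s)$.

Set $g_s=\tau(s)+k_{s,\lambda(s)}$. By (3), $d_I(g_s\circ F_{s,\lambda(s)})\le2r$. Convolve $g_s$ with a smooth, even probability density of small support. This gives a $C^1$-continuous family of diffeomorphisms, still equal to the identity on $\partial D$, for which the bound holds with $3r$. The family $(F_{s,\lambda(s)})$ is a deformation of $(F_s)$, and Theorem E applies to it. ∎

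### 3.5 Contractibility

We first describe $R_I$ when $I$ is a point.

**Lemma 3.5.1.** *For irrational $\omega$, the set $R_{\{\omega\}}$ is a closed ball of dimension $2n-1$. For rational $\omega$, it is a compact polyhedron.*

*Proof.* Let $\omega$ be irrational and $I(F)=\{\omega\}$. We recall why $F$ must be monotone.

Take a non-decreasing lift $h$ with $h\circ F^+=h+\omega$. The function $h+\omega-h\circ F^-$ is non-negative. Its integral against an invariant probability measure of $F^-$ on the circle is zero. It therefore vanishes on the lift $M$ of the support of that measure. The closed set $h(M)$ is forward invariant under translation by $\omega$ and is periodic, so $h(M)=\mathbb R$. Since $h$ and $F^-$ are monotone, the function vanishes everywhere. Hence $h\circ F=h+\omega$.

If $F(x)=F(y)$ with $x<y$, then $h$ is constant on $[x,y]$. The iterates of this interval are non-degenerate and pairwise disjoint modulo $1$, and there are no periodic orbits. This produces a wandering interval. But a real analytic circle map has none [MS, Chapter IV, Theorem A].

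So $R_{\{\omega\}}$ is the graph of $a^+_\omega$ over $\{P\in H_n:1+P'\ge0\}$. This is a compact convex set with non-empty interior in $H_n$.

For $\omega=p/q$, a map $F$ has rotation interval $\{\omega\}$ exactly when there are $x,y\in[0,1]$ with
$$(F^+)^q(x)\le x+p,\qquad (F^-)^q(y)\ge y+p .$$
Here $F^+(x)=\max_{[x-1,x]}F$ and $F^-(x)=\min_{[x,x+1]}F$. So $R_{\{\omega\}}$ is a compact subanalytic set, and such sets are triangulable [Ha]. ∎

**Proposition 3.5.2.** *The set $R_I$ is non-empty and contractible. If $\alpha<\beta$, then $\widehat R_I$ is $(2n-2)$-connected.*

*Proof.* By §3.3 and Lemma 3.5.1, $R_I$ is a compact ANR. The compact sets $\{F\in\mathcal S_n:d_I(F)\le4r\}$ decrease to $R_I$ as $r\to0$. Fix $r$ so small that this set retracts onto $R_I$.

Take a continuous family in $R_I$ parametrized by $\partial D$. Add $\varepsilon\sin2\pi nx$ to each member, with $\varepsilon>0$ small. This is a homotopy within $\{d_I\le r\}$ to a family with $b>0$. Extend the new family over $D$ within the convex set $\{b>0\}$. Lemma 3.4.2 deforms the extension to a family in $\mathcal T_n$ of order exactly $n$, on which $d_I\le4r$.

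Write the top term of this family as $b_s\sin(2\pi nx+\vartheta_s)$ with $b_s>0$. The map $\vartheta:D\to\mathbb R/2\pi\mathbb Z$ is homotopic to zero relative to $\partial D$. It therefore lifts to a real function vanishing on $\partial D$. Conjugating by the translation through $\vartheta_s/2\pi n$ returns the family to $\mathcal S_n$, without changing $d_I$ or the boundary values.

After retracting, we conclude that the original family is null-homotopic in $R_I$. Taking $D$ to be a point shows that $R_I\ne\emptyset$. A weakly contractible ANR is contractible.

For $\widehat R_I$ with $\alpha<\beta$, the boundary family has $P_s\neq0$. If $\dim D\le2n-1$, it extends over $D$ with $P_s\in V_n\setminus\{0\}$. Apply Lemma 3.4.2 and retract. ∎

This proves the first assertion of Theorem A and its last two items.

### 3.6 The homeomorphism type

Let $\alpha<\beta$. We use three results on topological manifolds.

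- A closed manifold homotopy equivalent to a sphere is homeomorphic to it (the Poincaré conjecture; see [Ne], [Fr], [MT]).
- A compact contractible manifold whose boundary is a sphere is a ball. This follows by capping off the boundary and applying the previous result and Brown's collar and Schoenflies theorems [Br].
- The closed region between two disjoint, nested, locally flat $(j-1)$-spheres in $\mathbb R^j$ is homeomorphic to $S^{j-1}\times[0,1]$ (the annulus theorem; see [Ki], [Qu]).

**Lemma 3.6.1.** *Let $\Sigma$ be the zero set of an edge difference $\Delta$ for $I$. Then $\Sigma\cong S^{2n-1}$ and $\Sigma\cap H_n\cong D^{2n-2}$.*

*Proof.* Suppose first that $\alpha$ and $\beta$ are irrational. Then $\Sigma\cong\widehat R_I$ is a closed $(2n-2)$-connected manifold of dimension $2n-1$, hence a sphere. Also $\Sigma\cap H_n\cong R_I$ is a compact contractible manifold. For $n=1$ it is a point. For $n\ge2$ its boundary $\Sigma\cap V_{n-1}$ is a sphere, by the first statement with $n-1$ in place of $n$. So it is a ball.

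In general, let irrational numbers $\alpha'$ and $\beta'$ tend to $\alpha$ and $\beta$ from the appropriate sides. Then $\Delta'=a^-_{\alpha'}-a^+_{\beta'}$ tends to $\Delta$ locally uniformly. By (2), the zero set $\Sigma'$ of $\Delta'$ eventually lies in any given neighborhood of $\Sigma$.

Patch the directions $Q$ of Lemma 3.3.1 by a partition of unity. This gives a smooth vector field near $\Sigma$ along which $\Delta$, and every $\Delta'$ close enough to it, increases at rate at least $2$. Short flow lines through $\Sigma$ fill a neighborhood of $\Sigma$, and each meets $\Sigma'$ exactly once. Hence $\Sigma\cong\Sigma'$.

The same construction can be made in $H_n$, with a field tangent to $V_{n-1}$ along the boundary. It gives $\Sigma\cap H_n\cong\Sigma'\cap H_n$. ∎

*End of the proof of Theorems A and B.* The lemma settles the case $\kappa=0$, so let $\kappa\ge1$.

Each $\Delta_i$ is negative at $0$ and positive near infinity, so $\{\Delta_i\le0\}$ is the region bounded by the sphere $\Sigma_i$. The two spheres are disjoint and nested. The annulus theorem gives
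$$\Omega\cong S^{2n-1}\times[0,1].$$

The manifold $\Omega\cap H_n$ is homotopy equivalent to $R_I$, hence contractible. Its boundary consists of the balls $\Sigma_1\cap H_n$ and $\Sigma_2\cap H_n$, attached to the two ends of $\Omega\cap V_{n-1}\cong S^{2n-3}\times[0,1]$. (This last set is empty when $n=1$.) So the boundary is a sphere and $\Omega\cap H_n$ is a ball. Extending a boundary homeomorphism by coning, we get
$$\Omega\cap H_n\cong D^{2n-2}\times[0,1],$$
with the sets $\Sigma_i\cap H_n$ corresponding to the two ends.

If $\kappa=1$, then $\widehat R_I\cong\Omega$ and $R_I\cong\Omega\cap H_n$, and we are done. If $\kappa=2$, the description of the fibers in §3.3 shows that the factor $[0,1]$ is replaced by the disc $\{(t,y):0\le t\le1,\ |y|\le t(1-t)\}$. ∎

Corollary C is the case $n=1$ of Lemmas 3.6.1 and 3.3.1.

## 4. Proof of Theorem A, Part II: Complex analytic part

### 4.1 Quasiconformal maps

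Each $F\in\mathcal T_n$ is entire and acts on the cylinder $X=\mathbb C/\mathbb Z$. For $\sigma\in L^\infty(X)$, put
$$F^*\sigma=(\sigma\circ F)\,\overline{F'}/F'.$$
Call $\sigma$ *symmetric* if $\sigma(\bar z)=\overline{\sigma(z)}$. Integrals over $X$ are taken with respect to area.

We use the kernel
$$K(z,\zeta)=\cot\pi(z-\zeta)+\cot\pi\zeta .$$
It decays exponentially as $|\operatorname{Im}\zeta|\to\infty$, and $\|K(z,\cdot)\|_1\le C(1+|\operatorname{Im}z|)$. The function $z\mapsto\int_XK(z,\cdot)\,\sigma$ is continuous and periodic, vanishes at $0$, and has $\bar\partial$-derivative $\sigma$.

For $\|\mu\|_\infty<1$, let $g^\mu$ be the quasiconformal homeomorphism of $\mathbb C$ that has Beltrami coefficient $\mu$ and fixes $0$ and $1$. We need the following standard facts [AB], [LV].

- The map $g^\mu$ commutes with $z\mapsto z+1$. If $\mu$ is symmetric, it restricts to an increasing lift.
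- For $\|\mu\|_\infty\le k<1$, the maps $g^\mu$ form a compact family, and they and their inverses are $O(1+|z|)$. They depend continuously on $\mu$ with respect to local convergence in measure.
- The value $g^{\mu+\varepsilon\sigma}(z)$ is holomorphic in $\varepsilon$. With $g=g^\mu$,
$$\frac{\partial}{\partial\varepsilon}\Big|_{\varepsilon=0}g^{\mu+\varepsilon\sigma}(z)=\int_XK(g(z),g(\zeta))\,g_\zeta(\zeta)^2\,\sigma(\zeta). \tag{4}$$

The next lemma is the basic step of Thurston's pullback construction [DH].

**Lemma 4.1.1.** *Let $F\in\mathcal T_n$ and let $\mu$ be symmetric with $\|\mu\|_\infty\le k<1$. Put $\tilde g=g^{F^*\mu}$ and $\tilde F=g^\mu\circ F\circ\tilde g^{-1}$.*

1. *The map $\tilde F$ belongs to $\mathcal T_n$ and has the same order as $F$. The pair $(\tilde F,F^*\mu)$ depends continuously on $(F,\mu)$.*
2. *The lifts $\tilde g\circ\tilde F$ and $g^\mu\circ F$ are conjugate by $\tilde g$.*
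3. *The Beltrami coefficient of $\tilde g^{-1}$ is $\tilde F^*\mu_0$ for some $\mu_0$ with $\|\mu_0\|_\infty\le k$.*

*Proof.* The map $\tilde F$ is entire and real. The function $\tilde F-\mathrm{id}$ is periodic and of exponential type, so it is a trigonometric polynomial. A map of order $\ell$ has exactly $2\ell$ critical points in $X$, counted with multiplicity. Hence the order is preserved. Continuity of $F^*\mu$ follows by changing variables on discs where $F$ is univalent, and continuity of $\tilde F$ follows from it.

Statement 2 is immediate. Statement 3 follows from $F\circ\tilde g^{-1}=(g^\mu)^{-1}\circ\tilde F$. ∎

### 4.2 Strict contraction

Let $m$ be a real measure on $\mathbb T$ of total mass zero. Define
$$\varphi_m(\zeta)=\int K(x,\zeta)\,dm(x)=\int\cot\pi(x-\zeta)\,dm(x).$$
This function is integrable on $X$ and holomorphic off $\mathbb T$. Its Fourier coefficients in the upper half-cylinder determine $m$, so it is not identically zero there unless $m=0$. The map $x\mapsto K(x,\cdot)$ is continuous into $L^1(X)$. Hence $m\mapsto\varphi_m$ is continuous from bounded sets of measures, with the weak-$*$ topology, into $L^1(X)$.

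Put
$$\gamma(F,m)=\|\varphi_m\|_1-\sup_{\|\sigma\|_\infty\le1}\Big|\int_X\varphi_m\,F^*\sigma\Big|\ \ge0 .$$
The next lemma is a form of Thurston's contraction principle for quadratic differentials [DH]. That principle is the basis of the transversality results of Epstein [Ep], and infinite degree is exploited in a related way at the end of [EKT]. We apply it to Cauchy transforms of arbitrary measures on the circle.

**Lemma 4.2.1.** *The function $\gamma$ is lower semicontinuous when $m$ ranges over a bounded set. It is positive if $m\neq0$ and $F$ is not a translation.*

*Proof.* Suppose $F_j\to F$, and $\sigma_j\to\sigma$ weak-$*$ in the unit ball of $L^\infty$. Then $F_j^*\sigma_j\to F^*\sigma$ weak-$*$. To see this, test against continuous functions supported in discs where $F$ is univalent; these span a dense subspace of $L^1(X)$. By weak-$*$ compactness, the supremum defining $\gamma$ is attained and is upper semicontinuous.

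Now let $F$ have order $\ell\ge1$ and $m\ne0$, and suppose $\gamma(F,m)=0$. Then some periodic $\sigma$ satisfies
$$\varphi_m\,F^*\sigma=|\varphi_m|\quad\text{almost everywhere.}$$

As $\operatorname{Im}z\to+\infty$ with $\operatorname{Re}z$ bounded, $F(z)=Ae^{-2\pi i\ell z}(1+o(1))$ with $A\ne0$. So on high vertical half-strips,
$$F=Ae^{-2\pi i\ell L},\qquad L(z)=z+o(1),$$
and $L$ is univalent there by Cauchy's estimate. It follows that $F$ has an inverse branch $z(w)$ on some half-plane $\{\operatorname{Im}w>M\}$, with image in a vertical half-strip of width less than $1$ above the real axis. This image injects into $X$.

The function $\psi(w)=\varphi_m(z(w))\,z'(w)^2$ is therefore holomorphic, not identically zero, and integrable on the half-plane. It satisfies $\psi\sigma=|\psi|$. Since $\sigma$ is periodic, the meromorphic function $\psi(w+1)/\psi(w)$ is positive almost everywhere. So it is a constant $c>0$. But then
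$$\int|\psi|=\sum_{j\in\mathbb Z}c^j\int_{0<\operatorname{Re}w<1}|\psi|=\infty,$$
a contradiction. ∎

### 4.3 Proof of Theorem D

Let $\nu$ be a real measure on $\mathbb T$ that annihilates all the functions $v+F'u-u\circ F$. By the Hahn–Banach theorem, it suffices to show that $\nu=0$.

Taking $v=0$ shows that the image measure $m=F_*\nu$ equals $F'\nu$. (Measures with this property are signed versions of the automorphic measures of exponent $-1$, used for circle homeomorphisms in [DY] and [GY].) Taking $v=1$ and $u=0$ shows that $m$ has total mass zero.

Let $\sigma\in L^\infty(X)$ have compact support in $X\setminus\mathbb T$. Then $F^*\sigma$ vanishes near $\mathbb T$. Put
$$W(z)=\int_XK(z,\cdot)\,\sigma,\qquad U(z)=\int_XK(z,\cdot)\,F^*\sigma .$$
Both functions are holomorphic near $\mathbb T$. Moreover $W$ is bounded and $U=O(1+|\operatorname{Im}z|)$.

The periodic function $v=W\circ F-F'U$ has zero $\bar\partial$-derivative, and
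$$v=O\big((1+|\operatorname{Im}z|)\,e^{2\pi\ell|\operatorname{Im}z|}\big).$$
So $v$ is a complex trigonometric polynomial of degree at most $\ell$, and $\nu$ annihilates it. This says $\int W\,dm=\int U\,dm$, that is,
$$\int_X\varphi_m\,\sigma=\int_X\varphi_m\,F^*\sigma .$$
By dominated convergence, this identity holds for all $\sigma\in L^\infty(X)$. Hence $\gamma(F,m)=0$, and Lemma 4.2.1 gives $m=0$.

Thus $F'\nu=0$, so $\nu$ is carried by the zeros of $F'$ in $\mathbb T$. There are at most $2\ell$ of them. Trigonometric polynomials of degree at most $\ell$ take arbitrary values on such a set, so $\nu=0$. ∎

### 4.4 Proof of Theorem E

Call a continuous family $(F_s,\mu_s)_{s\in D}$ *$k$-admissible* if

- $F_s\in\mathcal T_n$, and $\mu_s$ is symmetric with $\|\mu_s\|_\infty\le k$;
- $d_I(g^{\mu_s}\circ F_s)\le3r$ for all $s$;
- $\mu_s=0$ and $d_I(F_s)\le r$ on $\partial D$.

Continuity of $\mu_s$ refers to local convergence in measure.

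A translation on the left can always be absorbed into $F$. Indeed, $\tau+g\circ F$ is conjugate to $g\circ F(\cdot+\tau)$, and $F(\cdot+\tau)$ is a member of $\mathcal T_n$ of the same order. We may therefore assume that the given diffeomorphisms $g_s$ fix $0$. Extend them to the plane by $x+iy\mapsto g_s(x)+iy$. This gives a $k_0$-admissible family for some $k_0<1$.

Let $\mathcal Z$ be the set of pairs $(F,g^\mu|_{\mathbb R})$ with $F\in\mathcal T_n$, $\mu$ symmetric, $\|\mu\|_\infty\le k_0$ and $d_I(g^\mu\circ F)\le3r$. By (1) and §4.1, $\mathcal Z$ is compact. Since $g^\mu\to\mathrm{id}$ as $\|\mu\|_\infty\to0$, there is $k_1>0$ such that every $k_1$-admissible family satisfies $d_I(F_s)\le4r$. The theorem thus follows from finitely many applications of the next lemma.

**Lemma 4.4.1.** *There is $\eta_0>0$ such that, for $k_1\le k\le k_0$, every $k$-admissible family can be replaced by a $(k-\eta_0)$-admissible one, with $(F_s)$ changed by a deformation.*

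*Proof.* All constants below depend only on $n,I,r,k_0,k_1$. Fix $N$ with $Nr\ge5$ in the definition of $\Lambda^\pm$.

*Step 1. Pull back.* Replace $(F_s,\mu_s)$ by $(\tilde F_s,F_s^*\mu_s)$, as in Lemma 4.1.1. The new family is $k$-admissible. Applying that lemma to $t\mu_s$ for $0\le t\le1$ shows that $(\tilde F_s)$ is a deformation of $(F_s)$.

Rename the new family $(F_s,\mu_s)$, and put $g_s=g^{\mu_s}$ and $G_s=g_s\circ F_s$. What we have gained is that the Beltrami coefficient of $g_s^{-1}$ is now the pullback by $F_s$ of a coefficient of norm at most $k$.

For symmetric $\sigma$ with $\|\sigma\|_\infty\le k$, define a real periodic function by
$$W_{s,\sigma}(y)=\int_XK(y,g_s(\zeta))\,\big(\partial_\zeta g_s\big)^2\,(\sigma-\mu_s).$$
By (4) and Cauchy's estimates in $\varepsilon$, we have, uniformly on $\mathbb R$,
$$g^{\mu_s+\varepsilon(\sigma-\mu_s)}=g_s+\varepsilon\,W_{s,\sigma}\circ g_s+O(\varepsilon^2),\qquad |W_{s,\sigma}|\le C. \tag{5}$$
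The function $W_{s,\sigma}$ is affine in $\sigma$. By Cauchy's formula it is continuous in $s$.

*Step 2. Choose a direction at each $s$.* Put
$$\theta^+(s)=\rho^+(G_s)-\beta,\qquad \theta^-(s)=\rho^-(G_s)-\alpha.$$
We claim that there are constants $c,\delta>0$ with the following property. For each $s$, there are a symmetric $\sigma$ with $\|\sigma\|_\infty\le k-\delta$ and a real $\tau$ with $|\tau|\le C+2c$ such that, for both signs,
$$\begin{aligned}
\theta^\pm(s)\ge2r\ &\Longrightarrow\ W_{s,\sigma}+\tau<-c\ \text{ on }\Lambda^\pm(G_s),\\
\theta^\pm(s)\le-2r\ &\Longrightarrow\ W_{s,\sigma}+\tau>c\ \text{ on }\Lambda^\pm(G_s).
\end{aligned}\tag{6}$$

If (6) does not ask for opposite signs on the two sets, take $\sigma=0$ and $\tau=\pm(C+2c)$.

Suppose that it does ask for opposite signs. Then
$$\rho^+(G_s)-\rho^-(G_s)\ge r.$$
For $\alpha<\beta$ this follows from $7r<\beta-\alpha$. For $\alpha=\beta$ it follows from $\rho^+\ge\rho^-$ and the opposite signs of $\theta^\pm$.

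The pairs in $\mathcal Z$ satisfying this inequality form a compact set. On this set $F$ is never a translation, and the two sets $\Lambda^\pm$ stay a definite distance apart. Let $m=m_1-m_2$, where $m_1$ is a probability measure on the set where (6) asks for a positive sign, and $m_2$ is a probability measure on the other set. Differences of probability measures whose supports are a definite distance apart form a weak-$*$ compact set not containing $0$. Lemma 4.2.1 therefore gives a constant $\gamma_0>0$ with
$$\gamma(F_s,m)\ge\gamma_0 .$$

Drop the index $s$, and put $\psi=(\varphi_m\circ g)\,g_\zeta^2$. This function is symmetric, and
$$\|\psi\|_1\le\frac{\|\varphi_m\|_1}{1-k_0^2}\le C_1,\qquad \int W_\sigma\,dm=\int_X\psi\,(\sigma-\mu).$$
Let $\mu'$ be the Beltrami coefficient of $g^{-1}$. Since $\mu'\circ g=-\mu\,g_\zeta^2/|g_\zeta|^2$, we have
$$k|\psi|-\operatorname{Re}(\psi\mu)=|g_\zeta|^2\,\Big[k|\varphi_m|+\operatorname{Re}(\varphi_m\mu')\Big]\circ g .$$
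The bracket is non-negative, and $|g_\zeta|^2$ is at least the Jacobian of $g$. By Step 1, $\mu'=F^*\mu_0$ with $\|\mu_0\|_\infty\le k$. Hence
$$k\|\psi\|_1-\int_X\psi\mu\ \ge\ k\|\varphi_m\|_1+\operatorname{Re}\int_X\varphi_m\,F^*\mu_0\ \ge\ k_1\gamma_0 .$$

Choose $\delta\le k_1$ with $C_1\delta\le k_1\gamma_0/2$, and put $c=k_1\gamma_0/8$. The symmetric coefficient $\sigma=(k-\delta)\bar\psi/|\psi|$ then gives
$$\int W_\sigma\,dm=(k-\delta)\|\psi\|_1-\int_X\psi\mu\ \ge\ 4c .$$
The left side is affine in $\sigma$, and is affine and continuous in $m$. The measures $m$ range over a compact convex set. By the minimax theorem, a single $\sigma$ satisfies $\int W_\sigma\,dm\ge3c$ for all these $m$.

In other words, the minimum of $W_\sigma$ on the first set exceeds its maximum on the second by at least $3c$. Taking $-\tau$ to be the midpoint of these two numbers gives (6). This proves the claim.

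*Step 3. Make the choice continuous.* A pair $(\sigma,\tau)$ that satisfies (6) at $s$ also satisfies it at nearby points. This is because the hypotheses in (6) are closed conditions and $\Lambda^\pm(G_s)$ is upper semicontinuous. The conclusions of (6) are preserved by convex combinations. On $\partial D$ neither hypothesis holds, so we may use $(0,0)$ there. A partition of unity now gives a continuous choice $(\sigma_s,\tau_s)$ that vanishes on $\partial D$.

*Step 4. Move.* For $0<\varepsilon<1$, put
$$\hat\mu_s=\mu_s+\varepsilon(\sigma_s-\mu_s),\qquad \hat G_s=\varepsilon\tau_s+g^{\hat\mu_s}\circ F_s .$$
Then $\|\hat\mu_s\|_\infty\le k-\varepsilon\delta$. By (5),
$$\hat G_s=G_s+\varepsilon\,(W_{s,\sigma_s}+\tau_s)\circ G_s+O(\varepsilon^2).$$

The maps $G_s$ lie in a fixed compact set of lifts. We can therefore fix $\varepsilon$, independently of the family, so small that

- the error term is less than $\varepsilon c$;
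- Lemma 3.1.2 applies to $G_s$ and $\hat G_s$;
- $|\rho^\pm(\hat G_s)-\rho^\pm(G_s)|<r$.

By (6) and Lemma 3.1.2, $\rho^\pm$ does not increase if $\theta^\pm(s)\ge2r$, and does not decrease if $\theta^\pm(s)\le-2r$. In all cases it moves by less than $r$. Hence $d_I(\hat G_s)\le3r$.

Absorbing the translation, we find that $(F_s(\cdot+\varepsilon\tau_s),\hat\mu_s)$ is $(k-\varepsilon\delta)$-admissible. The lemma holds with $\eta_0=\varepsilon\delta$. ∎

This proves Theorem E, and with it Theorems A and B. ∎

## 5. Concluding remarks

The theorems on topological manifolds quoted in §3.6 serve only to recognize balls and spheres. They are not needed for contractibility or for Corollary C.

Two questions are left open.

- **Is $R_{\{p/q\}}$ a ball of dimension $2n$ for every $n$?** We have proved only that it is a contractible polyhedron. When $\rho^-=\rho^+$, the sets $\Lambda^\pm$ are no longer disjoint, and the proof of Lemma 3.3.1 does not apply.
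- **Are the level sets of topological entropy connected in $\mathcal S_n$?** For $n=1$ this was conjectured in [EKT]. Our method would need a substitute for Lemmas 3.1.2 and 3.4.1, both of which rely on the order properties of the rotation number.
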